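\documentclass[11pt,reqno]{amsart}
\usepackage[margin=2.4cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\ep}{\epsilon}
\newcommand{\se}{\sqrt{\epsilon}}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cN}{\mathcal N}
\newcommand{\cY}{\mathcal Y}
\newcommand{\p}{\partial}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\sech}{sech}

\title[Stability of hydraulic falls]{Stability of gradually varied hydraulic falls\\ for the gravity water wave system}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove the stability of hydraulic falls over long obstacles of arbitrary height for the two-dimensional irrotational Euler equations with a free surface. The linearized flow is bounded in the energy space and satisfies a local energy decay estimate. The same estimates hold for nonlinear perturbations of any finite energy, as long as the depth stays between two fixed bounds and the inclination of the surface stays below a fixed angle smaller than $\arcsin(2/3)\approx 41.8^\circ$. Global solutions with these properties converge locally to the fall.
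\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the two-dimensional gravity water wave system above a fixed bottom:
\begin{equation}\label{WW}
\left\{
\begin{aligned}
&\Delta\Phi=0 &&\text{for } B(X)<Y<S(t,X),\\
&\Phi_Y=B'\Phi_X &&\text{on } Y=B(X),\\
&S_t+\Phi_XS_X=\Phi_Y,\qquad \Phi_t+\tfrac12|\nabla\Phi|^2+S=Q &&\text{on } Y=S(t,X).
\end{aligned}\right.
\end{equation}
Here $S$ is the height of the free surface, $\Phi$ is the velocity potential and $Q$ is a constant. We are interested in steady flows running from left to right, and we choose units in which gravity and the flux of the steady flow are equal to one. A uniform stream of depth $d$ then has speed $1/d$, Froude number $d^{-3/2}$ and specific energy
\[
\mathsf e(d)=d+\frac1{2d^2}.
\]
A \emph{hydraulic fall} is a steady solution which passes, over an obstacle, from a subcritical stream of depth $d_->1$ to a supercritical stream of depth $d_+<1$. It is the flow seen over a weir or a sill, and the basic example of hydraulic control.

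Falls were computed for \eqref{WW} by Forbes \cite{Forbes} and by Dias and Vanden-Broeck \cite{DVB}. On the rigorous side, steady flows over small obstacles were analyzed by Mielke \cite{Mielke86}, and fronts sustained by a surface pressure are studied in \cite{CWZ}.

The evidence for the stability of falls is numerical. For the forced KdV equation, the simulations in \cite{DS,CDNV} indicate that the fall over a bump is stable. Page and P\u ar\u au \cite{PP} reached the same conclusion for \eqref{WW}. The closest work to ours is that of Keeler and Blyth \cite{KB}, who computed the spectrum of the linearization of \eqref{WW} over a Gaussian topography. They found that the monotone fall over a bump is spectrally stable, whereas the non-monotone fall over a dip is unstable. To our knowledge, no proof of stability, linear or nonlinear, has been given for any hydraulic fall solving \eqref{WW}.

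The usual methods do not apply. The second variation of the conserved Hamiltonian has infinitely many directions of each sign. This rules out the variational argument which gives the conditional stability of solitary waves with strong surface tension \cite{Mielke02}. For pure gravity solitary waves, Pego and Sun \cite{PS} obtained linear stability in exponentially weighted spaces, using the fact that all the radiation is carried to one side. Upstream of a fall, however, waves travel in both directions, and some have zero group velocity.

We prove here the linear stability and the conditional nonlinear stability of all falls which vary slowly enough, whatever the ratio $d_-/d_+$. The mechanism is that an accelerating stream extracts energy from the waves that it carries.

\subsection{Gradually varied falls}

We describe a steady flow $(S_*,\Phi_*)$ by the inverse $Z=X+iY$ of its complex potential $\zeta=x+iy$. Thus $Z$ is holomorphic near the strip $0\le y\le 1$, it satisfies $\Re Z'>0$ there, and it maps $y=0$ onto the bottom and $y=1$ onto the surface. We have $\Phi_*\circ Z=x$. Set
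\begin{equation}\label{VPi}
V=|Z'|^{-2},\qquad \Pi=\tfrac12V+\Im Z-Q,\qquad V_0(x)=V(x,1).
\end{equation}
Then $V$ is the square of the speed, $-\Pi$ is the pressure, and Bernoulli's condition reads $\Pi(x,1)=0$.

\begin{defi}\label{def}
Let $\ep>0$ and $\Lambda>1$. A steady flow is an \emph{$(\ep,\Lambda)$-fall} if $\Lambda^{-1}\le V_0\le\Lambda$ on $\R$ and $V_0$ extends holomorphically to $|\Im\zeta|<1/\ep$, with $\Re V_0'>0$ in this strip.
\end{defi}

In such a flow the surface descends and the fluid accelerates, on a length scale at least $1/\ep$. The amplitude is not assumed to be small. For small $\ep$, every function $V_0$ with these properties comes from an exact solution, by formula \eqref{Zformula} below. An example is $V_0=c_1+c_2\arctan(\ep\zeta)$, with $c_1,c_2$ chosen to give any two limiting depths $d_->d_+$. One can also prescribe the shape of the obstacle.

\begin{thm}\label{thm-ex}
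Let $b$ be holomorphic in a strip around $\R$ and real on $\R$, with $b(0)=1$, $b''(0)<0$ and $Xb'(X)<0$ for $X\ne0$. Assume that, for some $\alpha_\pm>0$ and $C>0$,
\[
|b(X+iY)|\le Ce^{-\alpha_\pm|X|}\quad(\pm X\ge0),\qquad
|b'(X)|\ge C^{-1}e^{-\alpha_\pm|X|}\quad(\pm X\ge1).
\]
Given $d_->1$, define $Q=\mathsf e(d_-)$, $d_+<1$ by $\mathsf e(d_+)=Q$, and $\Lambda=\max(d_-^2,d_+^{-2})$. For every $\ep>0$ there is $\delta_0>0$ with the following property. If $0<\delta\le\delta_0$, there exist a height $a=Q-\frac32+O(\delta^2)$ and an $(\ep,\Lambda)$-fall over the bottom $B(X)=a\,b(\delta X)$ whose depth tends to $d_\pm$ at $\pm\infty$.
\end{thm}

This applies for instance to $b=\sech^2$. The leading order height $Q-\frac32$ takes every positive value as $d_-$ varies.

\subsection{Main result}

Fix $\Lambda,M>1$. We shall see that for small $\ep$ the potential $\Phi_*$ of an $(\ep,\Lambda)$-fall extends harmonically to $B\le Y\le B+M$. A \emph{regular perturbation} of the fall on $[0,T)$, where $T\le\infty$, is a solution of \eqref{WW} of class $C^2$ up to the boundary with the following property: the functions $S-S_*$ and $\nabla_{t,X,Y}(\Phi-\Phi_*)$ and their first derivatives are bounded and square integrable in space, where they are defined, locally uniformly in time. This only serves to justify the computations, and no constant will depend on these norms. The relative energy is
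\[
\cE(t)=\int_\R\mathfrak e(t,X)\,dX,\qquad
\mathfrak e=\frac12\int_{B}^{S}|\nabla\Phi-\nabla\Phi_*|^2\,dY+\frac12(S-S_*)^2 .
\]

\begin{thm}\label{thm-nl}
Let $\Lambda,M>1$ and $0<L<2/\sqrt5$. There are $\ep_0,c,C>0$, depending only on $\Lambda,M,L$, such that the following holds for every $(\ep,\Lambda)$-fall with $\ep\le\ep_0$. If a regular perturbation satisfies
\begin{equation}\label{hyp}
M^{-1}\le S-B\le M,\qquad |S_X|\le L
\end{equation}
on $[0,T)\times\R$, then for all $t<T$
\begin{equation}\label{main}
\cE(t)+c\int_0^t\!\!\int_\R|S_*'(X)|\,\mathfrak e(\tau,X)\,dX\,d\tau\le(1+C\se)\,\cE(0).
\end{equation}
If $T=\infty$, then as $t\to\infty$ we have $S(t)\to S_*$ locally uniformly in $\R$, and $\nabla\Phi(t)\to\nabla\Phi_*$ locally uniformly in $\{B\le Y<S_*\}$.
\end{thm}

There is no restriction on the size of $\cE(0)$, and no bound on the velocity or the curvature enters the estimate. The slope $2/\sqrt5$ corresponds to the angle $\arcsin(2/3)\approx41.8^\circ$, well above the $30^\circ$ at the crest of Stokes' highest wave. Since $S_*'<0$ everywhere, \eqref{main} also shows that the fall is the only steady or time-periodic regular perturbation satisfying \eqref{hyp}. For small energies we recover conditional stability in its usual form.

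\begin{cor}\label{cor}
Assume in addition that $M>2\sqrt\Lambda$. For every $M_2>0$ there is $\cE_0>0$ with the following property. If a regular perturbation satisfies \eqref{hyp} at $t=0$, $\cE(0)\le\cE_0$, and $|S_{XX}|\le M_2$ on $[0,T)\times\R$, then \eqref{hyp} and the conclusions of Theorem \ref{thm-nl} hold on $[0,T)$.
\end{cor}

These two statements are conditional: we do not prove that solutions are global or that they never break. The perturbations are two-dimensional and irrotational. Moreover, Definition \ref{def} forces $S_*'$ to decay at most exponentially, and Theorem \ref{thm-ex} does not cover short obstacles or the Gaussian tails used in \cite{KB}.

\subsection{Linear stability}

At the linear level no condition is needed. Let $D=-i\p_x$ and $\mathfrak a=\Pi_y(\cdot,1)$, which is positive by Lemma \ref{lem-bg}. In the variable $x$, the linearization of \eqref{WW} at the fall is
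\begin{equation}\label{lin}
\eta_t=V_0\big(D\tanh D\,\psi-\eta_x\big),\qquad \psi_t=-V_0\psi_x-\mathfrak a\eta
\end{equation}
(see \eqref{sys}). The energy space $\mathcal H$ consists of the pairs $(\eta,\psi)$, with $\psi$ taken modulo constants, such that
\[
\|(\eta,\psi)\|_{\mathcal H}^2=\iint_{0<y<1}|\nabla\phi|^2+\int_\R\frac{\mathfrak a}{V_0}\,\eta^2<\infty .
\]
Here $\phi$ is harmonic, $\phi(\cdot,1)=\psi$ and $\phi_y(\cdot,0)=0$.

\begin{thm}\label{thm-lin}
Let $\Lambda>1$. There are $\ep_1,C>0$ such that, for every $(\ep,\Lambda)$-fall with $\ep\le\ep_1$, the system \eqref{lin} defines a strongly continuous group $e^{t\mathcal L}$ on $\mathcal H$, and
\[
\sup_{t\ge0}\|e^{t\mathcal L}\|\le1+C\se,\qquad
\int_0^\infty\!\!\int_\R V_0'\Big(\eta^2+\int_0^1|\nabla\phi|^2dy\Big)dx\,dt\le C\|(\eta,\psi)(0)\|_{\mathcal H}^2 .
\]
In particular $\mathcal L$ has no spectrum in $\Re\lambda>0$ and no eigenvalue on the imaginary axis.
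\end{thm}

\subsection{Main difficulties and outline of the proofs}

We work in the coordinates $(x,y)$. There the bottom is flat, the surface is $y=1+\eta$, and the perturbation of the potential has gradient $(u,v)$ and surface trace $\psi$. Put
\begin{equation}\label{md}
m=\tfrac12V_0'>0,\qquad d=V_0^{-1/2}.
\end{equation}
\begin{itemize}
\item \textbf{The energy transfer has no sign.} Following the relative energy method \cite{Daf,DiP}, we find that the energy of the perturbation changes at the rate
\[
-\iint m(u^2-v^2)-\frac12\int md^3\eta^2
\]
up to small errors. This is the work of the radiation stress of Longuet-Higgins and Stewart \cite{LHS}. It is coercive for long waves, for which $v$ is negligible. For short waves, $u$ and $v$ have the same size.

\item \textbf{Short waves.} We trade potential energy for kinetic energy by means of the virial $\int\eta\psi$. Its exact derivative over a flat bottom was computed by Alazard and Zuily \cite{AZ}. Related multipliers appear in \cite{Al}, and in the Morawetz inequality of Alazard, Ifrim and Tataru \cite{AIT} for small waves on still water.

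\item \textbf{Low frequencies of the potential.} The energy does not control $\psi$. We therefore subtract from $\psi$ its average on the intermediate scale $\ep^{-1/2}$. This creates cubic terms which are not small. They combine with a boundary term at the bottom into a perfect square (Lemma \ref{lem-kin}).

\item \textbf{Large perturbations.} A negative multiple of $v^2$ remains. We absorb it with a weighted form of the inequality of Friedrichs \cite{Fr} between conjugate harmonic functions, proved as in Horgan and Payne \cite{HP}. Only this step uses the value $2/\sqrt5$.

\item \textbf{The turning point.} In Theorem \ref{thm-ex}, the linearized steady problem is oscillatory upstream and elliptic downstream. A positive commutator, whose sign again comes from the acceleration, controls both the solution and the height of the obstacle.
\end{itemize}

\subsubsection*{Organization of the paper}
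Section \ref{s2} describes the steady flow and Section \ref{s3} derives the equations for the perturbation. Sections \ref{s4} and \ref{s5} contain the energy and virial estimates. Theorem \ref{thm-nl} is proved in Section \ref{s6}, Theorem \ref{thm-lin} in Section \ref{s7}, and Theorem \ref{thm-ex} in Appendix \ref{app}, which is independent of the rest.

\medskip
\noindent\textbf{Notations.} In Sections \ref{s2}--\ref{s7}, constants depend only on $\Lambda,M,L$, and $\ep$ is small in terms of these numbers. We write $f\asymp g$ if $C^{-1}g\le f\le Cg$. Single integrals are over $x\in\R$, and double integrals are over the fluid domain in the variables $(x,y)$.

\section{Preliminaries on the steady flow}\label{s2}

Set $M_1=2\sqrt\Lambda\,M$. In the next statement, $m$ and $d$ are evaluated at the real point $x$.

\begin{lem}\label{lem-bg}
We have $0<m\le\Lambda\ep$ and $|m'|\le2\ep m$. The map $Z$ extends holomorphically and injectively to $0\le y\le M_1$, and in this strip
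\begin{gather}
Z'=d+O(\ep),\qquad V_x=2m+O(\ep m),\qquad V_y=O(\ep m),\label{bg1}\\
\Pi=\big(d+O(\ep)\big)(y-1),\qquad \Pi_x=-m\big(d^3+O(\ep)\big)(y-1).\label{bg2}
\end{gather}
\end{lem}

\begin{proof}
The function $m$ has positive real part in the disc $|\zeta-x|<1/\ep$. The Schwarz lemma, applied to $(m-m(x))/(m+m(x))$, gives
\begin{equation}\label{harnack}
|m(\zeta)-m(x)|\le\frac{2\ep|\zeta-x|}{1-\ep|\zeta-x|}\,m(x).
\end{equation}
Hence $|m'|\le2\ep m$ on $\R$, and $\Lambda/2\ge\int m\ge m(x)\int e^{-2\ep|s|}ds=m(x)/\ep$.

Differentiating $\Pi(x,1)=0$ gives $\Im Z'(x+i)=-m(x)$. Since $\Re Z'>0$, we obtain for real $\zeta$
\begin{equation}\label{Zformula}
Z'(\zeta+i)=V_0(\zeta)^{-1/2}e^{-i\vartheta(\zeta)},\qquad \vartheta=\arcsin\big(mV_0^{1/2}\big).
\end{equation}
This is the classical reconstruction of a flow from its free surface; see \cite{John,Unruh}. By \eqref{harnack}, the right-hand side is holomorphic for $|\zeta-x|\le M_1+2$, and there
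\[
V_0(\zeta)=V_0(x)+O(\ep),\qquad \vartheta(\zeta)=\vartheta(x)+O(\ep m(x)).
\]
So $Z$ extends, and $Z'=d+O(\ep)$. It is injective because $\Re Z'>0$ on a convex set. The logarithmic derivative of \eqref{Zformula} is $-m/V_0-i\vartheta'$. Cauchy's estimates therefore give
\[
Z''/Z'=-md^2+O(\ep m),\qquad (Z''/Z')'=O(\ep m).
\]
Now $V_x=-2V\Re(Z''/Z')$ and $V_y=2V\Im(Z''/Z')$. This proves \eqref{bg1}, and also $V_{xy}=O(\ep m)$. Finally
\[
\Pi_y=\tfrac12V_y+\Re Z'=d+O(\ep),\qquad \Pi_{xy}=\tfrac12V_{xy}+\Re Z''=-md^3+O(\ep m),
\]
and \eqref{bg2} follows by integration from $y=1$.
\end{proof}

We set $R=\ep^{-1/2}$. Since $d'=-md^3$, the lemma implies
\begin{equation}\label{slow}
\frac{m(x')}{m(x)}=1+O(\se),\qquad \frac{d(x')}{d(x)}=1+O(\se)\qquad\text{for }|x-x'|\le R.
\end{equation}

\section{Decomposition of the solution and equations for the perturbation}\label{s3}

\subsection{Change of variables}

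Consider a regular perturbation satisfying \eqref{hyp}, and fix $L_1\in(L,2/\sqrt5)$. The map $Z$ sends the strip $0\le y\le M_1$ onto the region between two graphs. It rotates tangent vectors by $O(\ep)$, and $\p y/\p Y=\Re(1/Z')$ lies between $(2\sqrt\Lambda)^{-1}$ and $2\sqrt\Lambda$. Hence the image of the strip contains $\{B\le Y\le B+M\}$, and the fluid domain is the image of $\{0<y<h(t,x)\}$, where
\begin{equation}\label{hyph}
M_1^{-1}\le h\le M_1,\qquad |h_x|\le L_1 .
\end{equation}
We write
\[
h=1+\eta,\qquad \Phi\circ Z=x+\phi,\qquad (u,v)=\nabla\phi,\qquad \psi=\phi|_{y=h},\qquad J=1/V .
\]
Then $\phi$ is harmonic and $v=0$ on $y=0$. For a function $F(x,y)$ we put $F_h(x)=F(x,h(x))$. We also set
\[
G=(v-uh_x)_h,\qquad \cN=\big(\tfrac12(u^2-v^2)+h_xuv\big)_h,\qquad u_b=u|_{y=0},\qquad \rho=\int_0^hv\,dy .
\]
In the new coordinates, particles move with velocity $V(1+u,v)$, and Bernoulli's condition becomes $\phi_t+V(u+\frac12|\nabla\phi|^2)+\Pi=0$ on $y=h$. Since $\psi_t=(\phi_t+vh_t)_h$ and $\psi_x=(u+vh_x)_h$, we obtain
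\begin{equation}\label{sys}
\eta_t=V_h(G-\eta_x),\qquad \psi_t=-V_h(\psi_x+\cN)-\Pi_h .
\end{equation}

Define
\[
E=\frac12\iint|\nabla\phi|^2+\int\!\!\int_1^hJ\Pi\,dy\,dx,\qquad
\cD=\iint m|\nabla\phi|^2+\int m\eta^2 .
\]
Lemma \ref{lem-bg} gives $\cD\le C\ep E$. Moreover
\begin{equation}\label{equiv}
E=(1+O(\ep))\,\cE,\qquad \cD\asymp\int_\R|S_*'|\,\mathfrak e\,dX .
\end{equation}
Indeed, the measure $|\nabla\phi|^2dx\,dy$ is conformally invariant. The second term of $E$ is the integral of $|\Pi|\,dX\,dY$ over the region between the two surfaces. By \eqref{VPi} and \eqref{bg1} we have $\p_Y\Pi=1+O(\ep)$, so that $|\Pi|=(1+O(\ep))|Y-S_*(X)|$. This proves the first relation. For the second, we insert the weight $m$ in the same integrals. We then use \eqref{bg2} and the fact that $S_*'=-\tan\vartheta$, which gives $|S_*'(\Re Z)|\asymp m(x)$ throughout the strip.

\subsection{Integral identities and trace estimates}

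\begin{lem}\label{lem-id}
For a bounded Lipschitz function $F(x,y)$ and for $f\in H^1(\R)$,
\begin{align}
\int F_h\,\cN&=\iint\Big[\tfrac12F_y(u^2-v^2)-F_xuv\Big]+\frac12\int F(x,0)\,u_b^2,\label{id1}\\
\int F_h(\psi_xG+h_x\cN)&=\iint\Big[\tfrac12F_x(u^2-v^2)+F_yuv\Big],\label{id2}\\
\int f\psi_x&=\int fu_b-\int f'\rho.\label{id3}
\end{align}
\end{lem}

\begin{proof}
The fields $\big(-uv,\frac12(u^2-v^2)\big)$ and $\big(\frac12(u^2-v^2),uv\big)$ are divergence free. On the surface, their scalar products with $(-h_x,1)$ are $\cN$ and $\psi_xG+h_x\cN$ respectively. The Rellich identities \eqref{id1} and \eqref{id2} follow from the divergence theorem. For \eqref{id3}, use $\psi=\phi(\cdot,0)+\rho$.
\end{proof}

Fix an even function $\chi\in C_c^\infty(-1,1)$ with $\chi\ge0$, $\int\chi=1$ and $\hat\chi\ge0$, for instance a convolution square. Set
\[
\chi_R=R^{-1}\chi(\cdot/R),\qquad \bar f=\chi_R*f,\qquad U=\overline{u_b},\qquad \|f\|_m^2=\int mf^2 .
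\]
By \eqref{slow}, convolution with a function $g$ supported in $[-R,R]$ has norm at most $C\|g\|_{L^1}$ for $\|\cdot\|_m$.

\begin{lem}\label{lem-tr}
We have
\begin{gather*}
\|u_b\|_m^2+\|U\|_m^2+\|\rho\|_m^2\le C\cD,\qquad
\|\bar\psi_x-U\|_m^2+\|U_x\|_m^2\le CR^{-2}\cD,\\
\|\psi-\bar\psi\|_m^2+\iint m(\phi-\bar\psi)^2\le CR^2\cD .
\end{gather*}
\end{lem}

\begin{proof}
The even reflection of $u$ is harmonic in $|y|<1/M_1$. By the mean value property, $u_b(x)^2$ is at most a constant times the integral of $u^2$ over the part of the fluid where $|x'-x|<1$. This bounds $u_b$, hence $U$. The functions $\rho^2$ and $(\phi-\psi)^2$ are at most $M_1\int_0^hv^2dy$. Next, $\bar\psi_x-U=\chi_R'*\rho$ and $U_x=\chi_R'*u_b$. Finally
\[
|\psi-\bar\psi|(x)\le|\rho|(x)+|\bar\rho|(x)+\int_{x-R}^{x+R}|u_b|. \qedhere
\]
\end{proof}

\section{Energy estimate}\label{s4}

For a regular perturbation, the functionals below are locally Lipschitz in time, and their derivatives are understood almost everywhere. All the fluxes in $x$ are integrable, so there is no contribution from infinity.

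\begin{prop}\label{prop-E}
We have
\[
\frac{dE}{dt}=-\iint m(u^2-v^2)-\frac12\int md^3\eta^2+O(\ep\cD).
\]
\end{prop}

\begin{proof}
By Green's formula, the derivative of the kinetic term is
\[
\int\Big[\tfrac12|\nabla\phi|_h^2\,h_t+(\psi_t-v_hh_t)G\Big]=\int\big(G\psi_t+\cN h_t\big).
\]
The derivative of the potential term is $\int J_h\Pi_hh_t$. When we insert \eqref{sys}, the terms $G(V_h\cN+\Pi_h)$ cancel. Using \eqref{id2} with $F=V$, we get
\begin{align*}
\frac{dE}{dt}&=-\int V_h(\psi_xG+h_x\cN)-\int\Pi_hh_x\\
&=-\iint\Big[\tfrac12V_x(u^2-v^2)+V_yuv\Big]+\int\!\!\int_1^h\Pi_x\,dy\,dx .
\end{align*}
We conclude by \eqref{bg1} and \eqref{bg2}.
\end{proof}

The next lemma limits the size of the term in $v^2$. Let
\[
\kappa=L_1+\sqrt{1+L_1^2}.
\]
The condition $L_1<2/\sqrt5$ is equivalent to $\kappa^2<5$.

\begin{lem}\label{lem-Fr}
For both $W=0$ and $W=U$,
\[
\iint mv^2\le\kappa^2\iint m(u-W)^2+C\se\,\cD .
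\]
\end{lem}

\begin{proof}
Let $\tilde u=u-W$. The field $\mathbf T=\big(-\tilde uv,\frac12(\tilde u^2-v^2)\big)$ has divergence $W_xv$. The field $m(y-h)\mathbf T$ vanishes on the surface, so the divergence theorem gives
\[
\frac12\iint m\big(\tilde u^2-v^2+2h_x\tilde uv\big)+\iint(y-h)\big(mW_x-m'\tilde u\big)v=\frac12\int mh(u_b-W)^2\ge0 .
\]
The second integral is $O(\se\,\cD)$ by Lemmas \ref{lem-bg} and \ref{lem-tr}. Since $2h_x\tilde uv\le L_1(\kappa\tilde u^2+v^2/\kappa)$, we obtain
\[
(1-L_1/\kappa)\iint mv^2\le(1+L_1\kappa)\iint m\tilde u^2+C\se\,\cD .
\]
It remains to note that $1+L_1\kappa=\kappa^2(1-L_1/\kappa)$.
\end{proof}

\section{Virial estimate for the short waves}\label{s5}

Set
\[
N=\int_1^hJ\,dy,\qquad I=\int mN(\psi-\bar\psi).
\]

\begin{prop}\label{prop-I}
We have $|I|\le C\se\,E$ and
\[
\frac{dI}{dt}\ge\iint m\Big[\frac12(u-U)^2+\frac32v^2\Big]-\int md^3\eta^2-C\se\,\cD .
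\]
\end{prop}

The proof uses two lemmas. Let $A=mN-\overline{mN}$ and $\eta^*(x)=|\eta(x)|+R^{-1}\int_{x-R}^{x+R}|\eta|$. Note that $\eta^*\le C$ and $\|\eta^*\|_m^2\le C\cD$.

\begin{lem}\label{lem-A}
We can write
\[
V_hA=m\eta-\overline{m\eta}+f_1=m(h-\bar h)+f_2,\qquad\text{with}\quad |f_j|+|\p_xf_j|\le C\se\,m\eta^* .
\]
\end{lem}

\begin{proof}
By \eqref{bg1} and \eqref{hyph}, we have $\p_x(V_h)=O(\ep)$ and $V_hN-\eta=O(\ep|\eta|)$. Since $V_hJ_h=1$,
\[
\p_x(V_hN-\eta)=\p_x(V_h)\,N+V_h\int_1^hJ_x\,dy=O(\ep|\eta|).
\]
Thus $m(V_hN-\eta)$ satisfies the required bound. Next,
\begin{align*}
\big(V_h\overline{mN}-\overline{m\eta}\big)(x)&=\int\chi_R(x-x')\,m(x')\big[V_h(x)N(x')-\eta(x')\big]dx',\\
\big(\overline{m\eta}-m\bar\eta\big)(x)&=\int\chi_R(x-x')\,\big[m(x')-m(x)\big]\eta(x')\,dx' .
\end{align*}
By \eqref{slow}, in both integrals the factor multiplying $\chi_R$ and its derivative in $x$ are $O(\se\,m(x)|\eta(x')|)$. This proves the lemma, since $\eta-\bar\eta=h-\bar h$.
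\end{proof}

\begin{lem}\label{lem-kin}
We have
\[
\int mG(\psi-\bar\psi)-\int m(h-\bar h)\cN\ge\iint m\Big[\frac12(u-U)^2+\frac32v^2\Big]-C\se\,\cD .
\]
\end{lem}

\begin{proof}
Recall that $\ep R=R^{-1}=\se$. Green's formula and Lemma \ref{lem-tr} give
\begin{align*}
\int mG(\psi-\bar\psi)&=\iint\Big[m|\nabla\phi|^2-mu\bar\psi_x+m'u(\phi-\bar\psi)\Big]\\
&=\iint m(u^2+v^2-uU)+O(\se\,\cD).
\end{align*}
We apply \eqref{id1} with $F=m(y-\bar h)$. Since $|\bar h_x|=|\chi_R'*h|\le C/R$, we have $|F_x|\le C\se\,m$. Therefore
\[
-\int m(h-\bar h)\cN=-\frac12\iint m(u^2-v^2)+\frac12\int m\bar hu_b^2+O(\se\,\cD).
\]
By the symmetry of $\chi$, then \eqref{slow}, then Jensen's inequality,
\[
\int m\bar hu_b^2=\int h\,\overline{mu_b^2}\ge(1-C\se)\int mh\,\overline{u_b^2}\ge(1-C\se)\iint mU^2 .
\]
Combining the three formulas completes the square $\frac12(u-U)^2$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop-I}]
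Since $|N|\le C|\eta|$, Lemma \ref{lem-tr} gives $|I|\le CR\cD\le C\se\,E$. By \eqref{sys}, $N_t=G-\eta_x$. Also $\int mN(\psi_t-\bar\psi_t)=\int A\psi_t$. Hence $dI/dt=\mathcal K-\mathcal P+\mathcal C$, where
\begin{gather*}
\mathcal K=\int mG(\psi-\bar\psi)-\int V_hA\,\cN,\qquad \mathcal P=\int A\,\Pi_h,\\
\mathcal C=-\int m\eta_x(\psi-\bar\psi)-\int V_hA\,\psi_x .
\end{gather*}

The term $\mathcal K$ differs from the left-hand side in Lemma \ref{lem-kin} by $\int f_2\cN$. This is $O(\se\,\cD)$ by \eqref{id1} with $F=f_2(x)$, because $|f_2|+|\p_xf_2|\le C\se\,m$.

For $\mathcal P$, let $z=m^{1/2}d^{3/2}\eta$. By \eqref{bg1}, \eqref{bg2} and \eqref{slow},
\[
(mN)(x')\,\Pi_h(x)=\big(1+O(\se)\big)z(x')z(x)\qquad\text{for }|x-x'|\le R .
\]
Since $\hat\chi\ge0$, it follows that
\[
\mathcal P=\int z^2-\int z\,(\chi_R*z)+O(\se\,\cD)\le\int md^3\eta^2+C\se\,\cD .
\]

In $\mathcal C$ the leading terms cancel. Integrating by parts, and using Lemma \ref{lem-A} and \eqref{id3}, we find
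\[
\mathcal C=\int m'\eta(\psi-\bar\psi)-\int f_1\psi_x=\int m'\eta(\psi-\bar\psi)-\int f_1u_b+\int\rho\,\p_xf_1 .
\]
Each of the last three integrals is $O(\se\,\cD)$ by Lemma \ref{lem-tr}.
\end{proof}

\section{Proof of Theorem \ref{thm-nl}}\label{s6}

\emph{Step 1: a Lyapunov functional.} Since $\kappa^2<5$, we can fix $\theta\in(0,\frac12)$ so close to $\frac12$ that
\[
\lambda:=\kappa^2\,\frac{2-3\theta}{2+\theta}<1 .
\]
Let $\mathcal U=\iint m\big[u^2+\frac\theta2(u-U)^2\big]$. Propositions \ref{prop-E} and \ref{prop-I} give
\[
\frac d{dt}(E-\theta I)\le-\,\mathcal U+\Big(1-\frac{3\theta}2\Big)\iint mv^2-\Big(\frac12-\theta\Big)\int md^3\eta^2+C\se\,\cD .
\]
The two cases of Lemma \ref{lem-Fr} give
\[
\Big(1+\frac\theta2\Big)\iint mv^2\le\kappa^2\,\mathcal U+C\se\,\cD .
\]
The first two terms on the right of the differential inequality therefore add up to at most $-(1-\lambda)\mathcal U+C\se\,\cD$. The same bound shows that $\cD\le C\big(\mathcal U+\int m\eta^2\big)$ for small $\ep$. Hence, for small $\ep$,
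\begin{equation}\label{lyap}
\frac d{dt}(E-\theta I)\le-c\,\cD .
\end{equation}
We integrate in time and use $|I|\le C\se\,E$ and \eqref{equiv}. This proves \eqref{main}.

\emph{Step 2: convergence of the surface.} Let $T=\infty$. Then $E$ is bounded and $\cD\in L^1(0,\infty)$. For $\varphi\in C_c^\infty(\R)$, put $j_1(t)=\int\varphi N$ and $j_2(t)=\int\varphi\psi_x$. Since $m$ is bounded below on the support of $\varphi$, \eqref{id3} and Lemma \ref{lem-tr} show that $j_1,j_2\in L^2(0,\infty)$. Moreover
\[
j_1'=\iint\varphi'u+\int\varphi'\eta,\qquad j_2'=\int\varphi'\big[V_h(\psi_x+\cN)+\Pi_h\big].
\]
Both derivatives are bounded. For the second, apply \eqref{id1} and \eqref{id3} to the uniformly Lipschitz function $\varphi'V_h$. A Lipschitz function in $L^2(0,\infty)$ tends to zero, so $N(t)$ and $\psi_x(t)$ tend to zero as distributions. The functions $N(t)$ are uniformly bounded and uniformly Lipschitz, and $|N|\asymp|\eta|$. Thus $\eta(t)\to0$ locally uniformly.

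\emph{Step 3: convergence of the velocity.} The function $u-iv$ extends holomorphically to $|y|<h$ by reflection, and is bounded in $L^2$. Any sequence $t_n\to\infty$ therefore has a subsequence along which it converges locally uniformly in $|y|<1$ to a holomorphic function $u_\infty-iv_\infty\in L^2$. For fixed $y\in(0,1)$ and large $t$,
\[
\int\varphi\,u(t,x,y)\,dx=j_2(t)+\int\varphi'\int_y^hv\,dy'\,dx .
\]
Letting $t\to\infty$, we get $\|u_\infty(\cdot,y)\|_{H^{-1}}^2\le C(1-y)E(0)$. Since $u_\infty$ is harmonic and even in $y$, its Fourier transform in $x$ satisfies $\hat u_\infty(\xi,y)=\cosh(\xi y)\,\hat u_\infty(\xi,0)$. Letting $y\to1$, we conclude that $u_\infty=0$, and then $v_\infty=0$. Transporting Steps 2 and 3 by the fixed map $Z$ finishes the proof. \qed

\begin{proof}[Proof of Corollary \ref{cor}]
For small $\ep$, the fall itself satisfies \eqref{hyp} with a fixed margin, and $S_*''$ is bounded. As long as \eqref{hyp} holds, \eqref{main} gives $\|S-S_*\|_{L^2}^2\le C\cE_0$. By interpolation with the bound on $S_{XX}$, the norm $\|S-S_*\|_{W^{1,\infty}}$ is then less than half the margin if $\cE_0$ is small. This norm is continuous in time, because $S_{XX}$ is bounded and $S_t$ is bounded on compact time intervals. So \eqref{hyp} persists on $[0,T)$.
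\end{proof}

\section{Linear stability: proof of Theorem \ref{thm-lin}}\label{s7}

Let $K=\tanh D/D$ and $\mathcal B=\p_xK^{1/2}$, so that $-\mathcal B^2=D\tanh D$. With $q=\mathcal B\psi$, the space $\mathcal H$ becomes $L^2\times L^2$ and \eqref{lin} becomes
\[
\eta_t=-V_0\eta_x-V_0\mathcal Bq,\qquad q_t=-K^{1/2}\p_x\big(V_0K^{-1/2}q\big)-\mathcal B(\mathfrak a\eta).
\]
The coefficients are bounded together with all their derivatives. The right-hand side is a pseudodifferential operator of order one which is skew-symmetric on $\mathcal H$ up to a bounded operator. The standard energy method \cite[\S23.1]{Hor} shows that it generates a strongly continuous group on every $H^s\times H^s$. By density, it suffices to prove the estimates for real solutions with $(\eta,q)\in H^\infty$.

We now take $h=1$ in the definitions of $\cD$, $G$, $\rho$ and of the double integrals, while $\eta$ is the solution of \eqref{lin}. We set
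\[
E=\tfrac12\|(\eta,\psi)\|_{\mathcal H}^2,\qquad N=\eta/V_0,
\]
and define $I$ and $A$ from $N$ as before. Lemmas \ref{lem-id}, \ref{lem-tr}, \ref{lem-Fr} and \ref{lem-kin} only concern a harmonic function in a fixed domain, so they apply, with $\kappa=1$. By \eqref{lin} and \eqref{id2} with $F=V_0(x)$,
\[
\frac{dE}{dt}=-\int V_0\psi_xG-\int\mathfrak a\eta\eta_x=-\iint m(u^2-v^2)+\frac12\int\mathfrak a'\eta^2 .
\]
By \eqref{bg2}, $\mathfrak a=d+O(\ep)$ and $\mathfrak a'=-m(d^3+O(\ep))$. Thus the conclusion of Proposition \ref{prop-E} holds.

Next, $dI/dt=\mathcal K-\mathcal P+\mathcal C$, where $V_h$ and $\Pi_h$ are replaced by $V_0$ and $\mathfrak a\eta$, and where $\mathcal K=\int mG(\psi-\bar\psi)$. Since $h=\bar h=1$, the term $\mathcal K$ is exactly the left-hand side in Lemma \ref{lem-kin}. The first decomposition in Lemma \ref{lem-A} still holds, because $V_0N=\eta$ and $V_0(x)N(x')-\eta(x')=O(\se|\eta(x')|)$ for $|x-x'|\le R$. The estimates of $\mathcal P$ and $\mathcal C$ are therefore unchanged, and the conclusion of Proposition \ref{prop-I} holds.

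Step 1 of Section \ref{s6} now gives \eqref{lyap}, which implies both estimates of the theorem. The first one excludes spectrum in $\Re\lambda>0$. The second one excludes nonzero steady or time-periodic solutions, since $V_0'>0$. \qed

\appendix

\section{Construction of the falls: proof of Theorem \ref{thm-ex}}\label{app}

Fix $\ell=1+1/\ep$. In this appendix, constants depend on $b$, $d_-$ and $\ell$, but not on the small parameter $\delta$. We look for $Z$ in the form
\[
Z(\zeta)=\delta^{-1}\Xi(\delta\zeta)+ia\,b\big(\Xi(\delta\zeta)\big),
\]
with $\Xi$ holomorphic and real on $\R$. Then $Z$ maps $\R$ into the bottom. With $s=\delta x$ and $f^\pm(s)=f(s\pm i\delta)$, the quantity $\Pi(x,1)$ equals
\begin{equation}\label{F}
\mathcal F(\Xi,a,\delta)=\frac12\prod_\pm\frac1{(\Xi')^\pm\big(1\pm i\delta ab'(\Xi^\pm)\big)}
+\frac12\int_{-1}^1\Xi'(s+i\delta\tau)\,d\tau+\frac a2\sum_\pm b(\Xi^\pm)-Q .
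\end{equation}
We have to solve $\mathcal F=0$. This expression is even in $\delta$, and reduces to $\mathsf e(\Xi')+ab(\Xi)-Q$ at $\delta=0$.

\subsection{An approximate solution}

Let $a_0=Q-\frac32$. The hydraulic equation $\mathsf e(\mathsf d)+a_0b(X)=Q$ can be written
\[
(\mathsf d-1)^2\,\frac{2\mathsf d+1}{2\mathsf d^2}=a_0\big(1-b(X)\big).
\]
The signed square roots of the two sides are analytic with nonvanishing derivatives. So there is an analytic solution $\mathsf d(X)$ with $\mathsf d'<0$, $\mathsf d(0)=1$ and limits $d_\pm$. Since $\mathsf e'(d_\pm)\ne0$, it extends to a strip, where $\mathsf d-d_\pm=O(e^{-\alpha_\pm|X|})$ for $\pm X\ge0$. On the real half-lines, $-\mathsf d'\asymp e^{-\alpha_\pm|X|}$.

Let $\Xi_0'=\mathsf d(\Xi_0)$ with $\Xi_0(0)=0$, and let $H=\Xi_0'$. Set $\nu_\pm=\alpha_\pm d_\pm$ and
\[
\omega(s)=e^{-\nu_\pm|\Re s|}\qquad(\pm\Re s\ge0).
\]
In a thin strip, $\Xi_0$ is holomorphic, and $\Xi_0-d_\pm s=O(1)$ and $H-d_\pm=O(\omega)$ for $\pm\Re s\ge0$. The function $H-1$ vanishes there only at $s=0$. On $\R$ we have $-H'\asymp\omega$.

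We set
\[
\tilde\Xi=\Xi_0+\sum_{j=1}^7\delta^{2j}Hg_j,\qquad \tilde a=a_0+\sum_{j=1}^7\delta^{2j}a_j,
\]
where the $g_j$ are holomorphic in a strip, real on $\R$, and satisfy $g_j(0)=0$ and $g_j'=O(\omega)$. For any such choice, $\mathcal F(\tilde\Xi,\tilde a,\delta)$ is even and holomorphic in small complex $\delta$. It is $O(\omega)$ in a thinner strip, because $\mathsf e(d_\pm)=Q$. Since $\mathsf e'(H)H'+a_0b'(\Xi_0)H=0$, its coefficient of order $\delta^{2j}$ is
\[
(H-H^{-2})\,g_j'+a_jb(\Xi_0)-\Psi_j ,
\]
where $\Psi_j=O(\omega)$ depends only on the terms of index less than $j$. We choose inductively
\[
a_j=\Psi_j(0),\qquad g_j'=\frac{\Psi_j-a_jb(\Xi_0)}{H-H^{-2}} .
\]
The quotient is holomorphic at the simple zero $s=0$ and is $O(\omega)$. In a strip independent of $\delta$, we obtain
\begin{equation}\label{res}
\mathcal F(\tilde\Xi,\tilde a,\delta)=O(\delta^{16}\omega).
\end{equation}
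We denote by $\tilde Z,\tilde V,\tilde\Pi$ the corresponding functions of $\zeta$.

\subsection{The equation for the correction}

Let $w(x)=\omega(\delta x)$. Let $\cY$ be the space of functions holomorphic in $|\Im\zeta|<\ell$ and real on $\R$, with the norm
\[
\|r\|_\cY=\sup_{|y|<\ell}\ \sup_{x\in\R}\ w(x)^{-1}\|r(\cdot+iy)\|_{C^{1/2}([x-1,x+1])} .
\]
The operator $K=\tanh D/D$ is the convolution with $k(t)=\frac1\pi\log\coth(\pi|t|/4)$. The operator $\p_xK=i\tanh D$ is the principal value convolution with $-1/(2\sinh(\pi t/2))$. Both are bounded on $\cY$, uniformly in $\delta$, by the H\"older estimate for the Hilbert transform and the exponential decay of the kernels.

For $r\in\cY$, define $\Theta$ by $\Theta'=\sech(D)r$ and $\Theta(0)=0$. It is holomorphic in $|\Im\zeta|<\ell+1$, and
\[
\Theta'(\cdot\pm i)=r\mp\tanh(D)r,\qquad \frac{\Theta(\cdot+i)-\Theta(\cdot-i)}{2i}=Kr,\qquad |\Theta|\le C\delta^{-1}\|r\|_\cY .
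\]
We set
\[
\Xi(\delta\zeta)=\tilde\Xi(\delta\zeta)+\delta\,\tilde\Xi'(\delta\zeta)\Theta(\zeta),\qquad
\mathcal G(r,\beta)(\zeta)=\mathcal F(\Xi,\tilde a+\beta,\delta)(\delta\zeta).
\]
On the complexified ball $\|r\|_\cY+|\beta|<\delta$, we have $\Xi=\Xi_0+O(\delta)$ and
\[
\Xi'=\tilde\Xi'(1+\Theta')+\delta\,\tilde\Xi''\Theta=H+O(\delta w),
\]
in local H\"older norms. By \eqref{F} and $\mathsf e(d_\pm)=Q$, the map $\mathcal G$ is holomorphic and uniformly bounded from this ball into the complexification of $\cY$. By \eqref{res} and Cauchy's estimates, with $d\mathcal G$ denoting the differential,
\begin{equation}\label{G}
\|\mathcal G(0)\|_\cY\le C\delta^{16},\qquad \|d^2\mathcal G\|\le C\delta^{-2}\quad\text{on the ball of radius }\delta/2 .
\end{equation}

The first variation of $Z$ with respect to $r$ is $\tilde Z'\Theta$. It coincides with that of $\tilde Z(\zeta+\Theta(\zeta))$. Hence, for real $x$ and with the coefficients evaluated at $y=1$,
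\[
d\mathcal G(0)(r,\beta)=-\tilde Vr+\tilde\Pi_y\,Kr+\tilde\Pi_x\Re\Theta(x+i)+\beta\,\p_a\mathcal F .
\]
By \eqref{res}, the third term defines an operator of norm $O(\delta^{16})$ on $\cY$. Therefore
\begin{equation}\label{DG}
d\mathcal G(0)=-\tilde V\mathcal A+O(\delta^{16}),\qquad \mathcal A(r,\beta)=r-PKr-\beta\mu,
\end{equation}
where $P=\tilde\Pi_y/\tilde V$ and $\mu=\p_a\mathcal F/\tilde V$. As functions of $s=\delta x$, the coefficients are holomorphic in a fixed strip, where
\begin{equation}\label{coef}
\tilde V=H^{-2}+O(\delta^2\omega),\qquad P=H^3+O(\delta\omega),\qquad \mu=H^2b(\Xi_0)+O(\delta\omega).
\end{equation}
The first error is of order $\delta^2$ because the product in \eqref{F} is even in $\delta$. In particular $-P_x\asymp\delta w$ on $\R$, and $|P-P_\pm|\le Cw$ for $\pm x\ge0$, where $P_\pm=d_\pm^3$ and $P_->1>P_+$.

\subsection{Inversion of the linearized operator}

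\begin{lem}\label{lem-inv}
For small $\delta$, the operator $\mathcal A:\cY\times\R\to\cY$ is invertible and $\|\mathcal A^{-1}\|\le C\delta^{-6}$.
\end{lem}

\begin{proof}
We first work on the real line, in the space $L^\infty_w$ with norm $|f|_w=\|f/w\|_{L^\infty}$. Let $r\in L^\infty_w$, $f=\mathcal A(r,\beta)$ and $p=Kr$. Then $p\in H^1\cap L^\infty_w$ and
\[
\mathcal Tp+(1-P)p=f+\beta\mu,\qquad \mathcal T=D\coth D-1=-\p_x^2K_0 .
\]
Here $K_0$ has the symbol $\sum_{n\ge1}2/(\xi^2+n^2\pi^2)$ and the kernel $-\frac1\pi\log(1-e^{-\pi|t|})$. The operator $\p_xK_0$ is bounded and skew-adjoint on $L^2$.

\emph{Step 1: the commutator estimate.} Let $x_0$ be the point where $P=1$. By \eqref{coef}, $x_0=O(1)$ and $\mu_0:=\mu(x_0)=1+O(\delta)$. The function $\gamma=(\mu-\mu_0)/(1-P)$ is holomorphic and uniformly bounded in a fixed strip of the variable $s$. It differs from its limits $-\mu_0/(1-P_\pm)$ by $O(\omega)$. Hence $|\gamma_x|\le C\delta w$ and $|\mathcal T\gamma_x|\le C\delta^3w$. The function $z=p-\beta\gamma$ has the limits $\beta\mu_0/(1-P_\pm)$ and satisfies
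\[
\mathcal Tz+(1-P)z=\beta\mu_0-\beta\mathcal T\gamma+f .
\]
We multiply by $z_x$ and integrate. Since $\int z_x\mathcal Tz=0$, we find
\[
\frac{\beta^2\mu_0^2}2\Big(\frac1{1-P_+}+\frac1{P_--1}\Big)+\frac12\int|P_x|z^2=-\beta\int z\,\mathcal T\gamma_x-\int fz_x .
\]
The first term on the right is at most $C\delta^2|\beta|(\delta\int wz^2)^{1/2}$, and is absorbed by the left-hand side. Also $\|f\|_{L^2}\le C\delta^{-1/2}|f|_w$ and $\|z_x\|_{L^2}\le C\delta^{-1/2}(|r|_w+|\beta|)$. Therefore
\begin{equation}\label{mourre}
\sigma^2:=\beta^2+\delta\int wp^2\le C\delta^{-1}|f|_w\big(|r|_w+|\beta|\big).
\end{equation}

\emph{Step 2: decay.} Let $\sigma_1=\sigma+|f|_w$. From $r=Pp+f+\beta\mu$ we get $\int wr^2\le C\delta^{-1}\sigma_1^2$. The Cauchy--Schwarz inequality in $p=k*r$ then gives
\begin{equation}\label{start}
|p|\le C\delta^{-1/2}\sigma_1\,w^{-1/2}.
\end{equation}
For each choice of sign,
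\[
(D\coth D-P_\pm)p=F_\pm:=(P-P_\pm)p+f+\beta\mu .
\]
In a thin fixed strip, the function $(\xi\coth\xi-P_\pm)^{-1}-\tanh\xi/\xi$ is meromorphic and $O(|\xi|^{-2})$ at infinity. For $P_+$ it has no pole, and for $P_-$ it has two simple real poles. The Fourier transforms of $p$ and $F_\pm$ are holomorphic near $\R$, so we may invert them on a line just below the real axis. This gives $p=\Gamma_\pm*F_\pm$, with
\[
|\Gamma_+(t)|\le k(t)+Ce^{-c|t|},\qquad |\Gamma_-(t)|\le k(t)+Ce^{-c|t|}+C\,\mathbf 1_{t>0}.
\]
Suppose that $|p|\le C_*w^\tau$, with $\tau\in\{-\frac12,0\}$ and $C_*\ge\sigma_1$. Then $|F_\pm|\le CC_*w^{\tau+1}$ on the half-line $\pm x\ge0$, and $|F_\pm|\le CC_*w^{\tau}$ on the other half-line. In particular,
\[
|F_\pm(x')|\le CC_*\,w(x)^{\tau+1}e^{C\delta|x-x'|}\qquad(\pm x\ge0,\ x'\in\R).
\]
We use $\Gamma_\pm$ for $\pm x\ge0$, and we note that $\int_{-\infty}^xw^{\tau+1}\le C\delta^{-1}w(x)^{\tau+1}$ for $x\le0$. This yields $|p|\le C\delta^{-1}C_*w^{\tau+1}$ on $\R$.

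Starting from \eqref{start}, we apply this with $\tau=-\frac12$, and then with $\tau=0$ since $w\le1$. We obtain $|p|_w\le C\delta^{-5/2}\sigma_1$, hence $|r|_w+|\beta|\le C\delta^{-5/2}\sigma_1$. Together with \eqref{mourre}, this gives
\begin{equation}\label{apriori}
|r|_w+|\beta|\le C\delta^{-6}|f|_w .
\end{equation}

\emph{Step 3: surjectivity.} We use Krein's theorem \cite{Krein}: if $g\in L^1(\R)$ and $1-\hat g$ does not vanish on $\R$, then the operator $f\mapsto f-\int_0^\infty g(\cdot-t)f(t)\,dt$ is Fredholm on $L^\infty(0,\infty)$, and its index is, up to sign, the winding number of $1-\hat g$.

Consider $w^{-1}(1-PK)w$ on $L^\infty(\R_-)\oplus L^\infty(\R_+)$. Its off-diagonal blocks and the terms containing $P-P_\pm$ are compact, by the Arzel\`a--Ascoli theorem. What remains is the direct sum of two Wiener--Hopf operators, with symbols
\[
1-P_\pm\hat k(\xi\pm i\nu_\pm\delta),\qquad \hat k(\xi)=\tanh\xi/\xi .
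\]
For small $\delta$, the symbol with $P_+<1$ has positive real part. The real function $1-P_-\hat k$ has two simple zeros, with derivatives of opposite signs. After the shift, the symbol passes once above and once below the origin, so its winding number is $\pm1$. Thus $1-PK$ has index $\pm1$ on $L^\infty_w$. It is injective by \eqref{apriori}, so the index is $-1$. Consequently $\mathcal A:L^\infty_w\times\R\to L^\infty_w$ has index zero, and it is bijective by \eqref{apriori}.

\emph{Step 4: analyticity.} Write $k=k_1+k_2$, where $k_1$ is the convolution of $k$ with a narrow Gaussian of unit mass, and let $K_1,K_2$ be the corresponding operators. We fix the Gaussian, independently of $\delta$, so that $\int|k_2|e^{|t|}dt$ is small enough for $PK_2$ to have norm at most $\frac12$ on both $L^\infty_w$ and $\cY$. The kernel $k_1$ is entire and is $O(e^{-|\Re t|})$ in every horizontal strip. Hence $K_1$ maps $L^\infty_w$ into $\cY$, uniformly in $\delta$. If $f\in\cY$, the solution found above satisfies
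\[
r=(1-PK_2)^{-1}\big(PK_1r+f+\beta\mu\big).
\]
So $r\in\cY$, and the required bound follows from \eqref{apriori}.
\end{proof}

\subsection{End of the proof}

By \eqref{DG} and Lemma \ref{lem-inv}, $\|d\mathcal G(0)^{-1}\|\le C\delta^{-6}$. By \eqref{G}, the map $\mathrm{Id}-d\mathcal G(0)^{-1}\mathcal G$ sends a ball of radius $C\delta^{10}$ in $\cY\times\R$ into itself, with Lipschitz constant $O(\delta^{-6}\delta^{-2}\delta^{10})=O(\delta^2)$. Its fixed point solves $\mathcal F=0$, with $a=a_0+O(\delta^2)$ and $\Xi'=\tilde\Xi'+O(\delta^{10}w)$.

On $0\le y\le1$ we have $Z'=H(\delta x)+O(\delta w)$. Thus $Z$ defines a steady flow over the bottom $ab(\delta X)$, with limiting depths $d_\pm$. The function $V_0$ is the product in \eqref{F}. It is holomorphic in $|\Im\zeta|<\ell$, where it equals $H(\delta\zeta)^{-2}+O(\delta^2w)$ by \eqref{coef}. By Cauchy's estimate,
\[
V_0'(x+iy)=\delta\,(H^{-2})'(\delta x)+O(\delta^2w(x))\qquad\text{for }|y|<\ell-1=1/\ep .
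\]
Since $(H^{-2})'\asymp\omega$ on $\R$, we have $\Re V_0'>0$ in this strip for small $\delta$. In particular $V_0$ increases from $d_-^{-2}$ to $d_+^{-2}$ on $\R$. The flow is therefore an $(\ep,\Lambda)$-fall. \qed

\end{document}
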